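\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\capa}{\mathrm{cap}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Quasi-isometric rigidity of random interlacements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begingroup
\renewcommand{\thefootnote}{}
\footnotetext{MSC2020: Primary 60K35; Secondary 51F30, 82B43.}
\footnotetext{Keywords: Random interlacement; quasi-isometry; rigidity; random walk; capacity.}
\endgroup

\begin{abstract}
We study the random interlacement on $\Z^d$, $d\geq 3$, as a metric space with its graph distance.
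We show that at every level $u>0$, with probability one,
(1) two independent samples are not quasi-isometric, and
(2) every quasi-isometry from a sample to itself moves a distant vertex $x$ by at most a power of $\log|x|$.
The bound in (2) is optimal up to the value of the power.
Statement (1) answers, for random interlacements, Ab\'ert's question of whether independent infinite percolation clusters are quasi-isometric.
\end{abstract}

\section{Introduction}

Sznitman's random interlacement \cite{Sz} is the trace of a Poissonian cloud of doubly infinite random walk paths in $\Z^d$, $d\geq 3$.
It is a connected graph which resembles the lattice on large scales: its graph distance obeys a shape theorem \cite{CP}, and the random walk on it obeys an invariance principle \cite{PRS}.
On the other hand, it contains arbitrarily large defects. One may ask whether the defects of two samples can be matched with bounded distortion.

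Questions of this kind go back to Ab\'ert, who asked in 2003 whether the infinite clusters of two independent percolations on a Cayley graph are almost surely quasi-isometric, see \cite{Pe} and \cite{Ab}.
Progress has mostly concerned Bernoulli subsets with the metric of the ambient space.
After partial results of Peled \cite{Pe}, Basu and Sly \cite{BS} gave a positive answer on $\Z$, and Basu, Sidoravicius and Sly \cite{BSS} extended the method to Lipschitz embeddings of random fields.
The work closest to ours is that of Li, Yu and Zheng \cite{LYZ}. They gave a negative answer on a product of two regular trees, and showed that the quasi-isometries of a sample are close to the identity.
Their proof relies on the rigidity of the ambient space, which has rank two.

In this paper we obtain both conclusions for the random interlacement with its graph distance, in all dimensions and at all levels.
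Here the ambient space is of no help, since every invertible linear map gives a quasi-isometry of $\Z^d$.
We know of no earlier published result of this type for a percolation model on $\Z^d$.

\subsection{The model}\label{sec:model}

Fix $d\geq 3$ and $u>0$. Let $P_x$ be the law of the simple random walk $X$ started at $x\in\Z^d$.
For a finite set $U\subset\Z^d$ and $x\in U$, put
\[
e_U(x)=P_x(X_t\notin U\text{ for all }t\geq 1),\qquad \capa(U)=\sum_{x\in U}e_U(x).
\]
The interlacement process at level $u$ is a translation invariant Poisson point process of doubly infinite nearest-neighbor trajectories, taken modulo time shift \cite[Theorem~1.1]{Sz}. For every finite $U$ it has the following properties.
\begin{itemize}
\item[(1)] The number of trajectories that visit $U$ is Poisson with mean $u\,\capa(U)$.
\item[(2)] Given this number, the trajectories enter $U$ at independent points with law $e_U/\capa(U)$, and continue from there as independent simple random walks.
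\end{itemize}
The \emph{interlacement graph} $\I$ consists of the vertices and edges traversed by the trajectories. We write $\P$ for its law.

\subsection{The result}

Let $\rho_G$ denote the graph distance in a connected graph $G$, and let $M\geq 1$.
A map $f$ from the vertices of $G$ to those of $G'$ is an \emph{$M$-embedding} if
\[
M^{-1}\rho_G(x,y)-M\leq \rho_{G'}(f(x),f(y))\leq M\rho_G(x,y)+M\qquad\text{for all }x,y.
\]
It is an \emph{$M$-quasi-isometry} if, in addition, every vertex of $G'$ is within distance $M$ of its image.
Two graphs are \emph{quasi-isometric} if such a map exists for some $M$.

\begin{theorem}\label{thm:independent}
Let $d\geq 3$ and $u>0$. Two independent interlacement graphs at level $u$ are almost surely not quasi-isometric.
\end{theorem}

\begin{theorem}\label{thm:self}
Let $d\geq 3$ and $u>0$. For each $M$ there is $\kappa=\kappa(d,u,M)<\infty$ such that, almost surely, every $M$-quasi-isometry $f:\I\to\I$ satisfies
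\[
|f(x)-x|\leq(\log|x|)^{\kappa}\qquad\text{for all but finitely many }x\in\I.
\]
On the other hand, $\I$ almost surely has a graph automorphism $f$ with $|f(x)-x|\geq(\log|x|)^{1/d}$ for infinitely many $x$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:independent} implies that $\I$ is quasi-isometric to any fixed locally finite graph with probability zero. By Fubini's theorem, it is then almost surely not quasi-isometric to an independent interlacement at any other level, or to an independent Bernoulli cluster.
\end{remark}

\begin{remark}
We do not settle Ab\'ert's question for two Bernoulli clusters. Our argument needs long isolated strands to have polynomial probability once a box has been emptied, whereas in supercritical Bernoulli percolation their probability is exponentially small.
\end{remark}

Here is an informal outline of the proof.
We look for \emph{landmarks}. These are rare finite pieces of $\I$ which come in so many types that a distorted copy of one prescribed type is much rarer than a landmark of unspecified type.
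A quasi-isometry then finds no nearby place to send a landmark to.
The difficulty is that distortion can make a rare object much more likely. For instance, a gap in a Bernoulli subset of $\Z$ becomes exponentially more likely when it is shortened by a constant factor.

For interlacements, the price of emptying a box is governed by its capacity, which is negligible compared with its volume.
In an empty box, a single trajectory can draw a prescribed graph with $N$ vertices and edges of length about $K$ with probability $K^{-CN}$.
The graph can be read off from the drawing even after distortion by a small power of $K$.
We may therefore multiply the permitted distortion by $8M^3$ a number of times proportional to $\log K$.
Probabilities do not exceed one, so one of these steps raises the probability by a factor of at most $e^{\Gamma N}$, where $\Gamma$ depends only on $d$ and $M$.
Since there are far more than $e^{\Gamma N}$ graphs that can be drawn at this price, we obtain landmarks.

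Section~\ref{sec:notation} contains notation and the estimates on distances and correlations that we need.
We construct the landmarks in Section~\ref{sec:landmarks}, and deduce both theorems in Section~\ref{sec:matching}.

\section{Notation and facts about distances and correlations}\label{sec:notation}

We use the norm $|x|=\max_i|x_i|$ on $\R^d$ and write $e_1,\dots,e_d$ for the coordinate vectors.
Let $B(x,R)=\{y\in\Z^d:|y-x|\leq R\}$ and $B(R)=B(0,R)$, and let $\partial B$ be the inner vertex boundary of a box $B$.
The closed ball for $\rho_G$ is denoted by $B_G(x,R)$.
The letters $c$ and $C$ stand for positive constants that depend only on $d$ and $u$ and may vary between occurrences. A further dependence is shown by a subscript, as in $C_M$. Numbered constants are fixed.

Let $g$ be the Green function of the walk. We use the standard estimates (see \cite{La})
\begin{equation}\label{eq:standard}
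P_x(X_t=y)\leq Ct^{-d/2},\qquad g(x,y)\leq C|x-y|^{2-d},\qquad \capa(B(L))\leq CL^{d-2},
\end{equation}
and the fact that the walk from $x$ visits $U$ with probability $\sum_{y\in U}g(x,y)e_U(y)$. Moreover,
\begin{equation}\label{eq:escape}
e_{B(L)}(x)\geq c/L\qquad\text{for }x\in\partial B(L).
\end{equation}
Indeed, by the gambler's ruin estimate, the walk reaches distance $CL$ from the box before returning to it with probability at least $c/L$. From there it escapes with probability at least $1/2$ if $C$ is large.

For a finite path $\gamma$ we write $|\gamma|$ for its length and $\gamma^-,\gamma^+$ for its endpoints.
By properties (1) and (2), the parts of the trajectories between their first and last visits to $U$ form a Poisson process on the paths with both ends in $U$, with intensity
\begin{equation}\label{eq:nu}
\nu_U(\gamma)=u\,e_U(\gamma^-)\,(2d)^{-|\gamma|}\,e_U(\gamma^+).
\end{equation}
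Its total mass is $u\,\capa(U)$.

We need one result on the connectivity of $\I$. It is \cite[Proposition~1]{RS2}, proved there with the capacity method of \cite{RS1}: with probability at least $1-C\exp(-c\ell^{1/6})$, the set $\I\cap B(\ell)$ is non-empty and any two of its vertices are joined by a path of $\I$ inside $B(2\ell)$.

\begin{lemma}\label{l:distance}
Almost surely, for all large $R$ and all $x,y\in\I\cap B(R)$,
\[
|x-y|\leq\rho_{\I}(x,y)\leq(\log R)^{8d}|x-y|.
\]
\end{lemma}
\begin{proof}
Let $\ell=\lceil(\log R)^7\rceil$. By the Borel--Cantelli lemma, for all large integers $R$ the event just quoted holds around every point of $B(R)$, with radii $\ell$ and $\ell+1$.
Take $x=z_0,\dots,z_j=y$ in $B(R)$ with $j=|x-y|$ and $|z_i-z_{i+1}|\leq 1$. Choose $x_i\in\I\cap B(z_i,\ell)$ with $x_0=x$ and $x_j=y$.
Then $x_i$ and $x_{i+1}$ are connected inside $B(z_i,2\ell+2)$, so $\rho_\I(x_i,x_{i+1})\leq(4\ell+5)^d$. This gives the upper bound, and the lower bound is trivial.
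\end{proof}

The usual decoupling inequalities either concern monotone events \cite{PT} or have a polynomial additive error \cite{BGP}. Our events are rare and not monotone, so we prove a multiplicative bound.

\begin{lemma}\label{l:decoupling}
The following holds for all large $D$. Let $1\leq k,L\leq D^{1/(10d)}$, and let $x_1,\dots,x_k$ be at mutual distances at least $2D$. If the event $A_i$ is determined by the restriction of $\I$ to $B_i=B(x_i,L)$, then
\[
\P\Big(\bigcap_{i=1}^kA_i\Big)\leq(1+D^{-1/4})\prod_{i=1}^k\P(A_i)+\exp(-D^{1/5}).
\]
\end{lemma}
\begin{proof}
Let $U=\bigcup_iB_i$. Split the visits of a trajectory to $U$ into maximal runs of visits to the same box.
We call the part of the trajectory from the first to the last visit of a run a \emph{sojourn}. Both of its ends lie in $\partial B_i$ for some $i$.
Let $\Pi$ be the point measure formed by all sojourns of all trajectories.
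Let $\Pi^*$ be a Poisson process with intensity $\nu=\sum_i\nu_{B_i}$.
The event $A_i$ is a function of the sojourns with ends in $B_i$, and by \eqref{eq:nu} the corresponding events for $\Pi^*$ are independent, with probabilities $\P(A_i)$.

The paths that can link two given consecutive sojourns have total weight at most $C/D$, by the bound on $g$. Also $e_U\leq e_{B_i}$ on $B_i$.
Hence, by \eqref{eq:escape} and \eqref{eq:nu}, the trajectories with a given sequence of sojourns $(\gamma_1,\dots,\gamma_r)$ have intensity at most
\[
\varepsilon^{r-1}\nu(\gamma_1)\cdots\nu(\gamma_r),\qquad\text{where }\varepsilon=CL^2/D.
\]
Let $\mathcal A$ be a set of point measures of total mass $m\geq1$, and let $\Sigma$ be the sum of $\nu(\gamma_1)\cdots\nu(\gamma_m)$ over all sequences with $\sum_a\delta_{\gamma_a}\in\mathcal A$.
A sequence of length $m$ can be cut into $j$ non-empty consecutive parts in $\binom{m-1}{j-1}$ ways. Therefore
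\[
\P(\Pi\in\mathcal A)\leq e^{-u\,\capa(U)}\sum_{j=1}^m\frac1{j!}\binom{m-1}{j-1}\varepsilon^{m-j}\,\Sigma,
\qquad
\P(\Pi^*\in\mathcal A)=e^{-u\sum_i\capa(B_i)}\frac{\Sigma}{m!}.
\]
Put $\Delta=\sum_i\capa(B_i)-\capa(U)$. Since $m!/j!\leq m^{m-j}$, we get
\begin{equation}\label{eq:density}
\P(\Pi\in\mathcal A)\leq e^{u\Delta}(1+\varepsilon m)^m\,\P(\Pi^*\in\mathcal A),
\end{equation}
which also holds for $m=0$.
A walk started in one box visits another with probability at most $\beta=CkL^{d-2}/D$. Thus $\Delta\leq CkL^{d-1}\beta\leq CD^{-4/5}$.
For $m\leq D^{1/4}$ we have $\varepsilon m^2\leq CD^{-2/5}$, so the factor in \eqref{eq:density} is at most $1+D^{-1/4}$.

It remains to bound the total mass $|\Pi|$. The number of trajectories that visit $U$ is Poisson with mean at most $CD^{1/10}$.
Their numbers of sojourns are independent and dominated by geometric variables with continuation probability $\beta\leq1/4$.
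So $\mathbb E\,2^{|\Pi|}\leq\exp(CD^{1/10})$, and $\P(|\Pi|>D^{1/4})\leq\exp(-D^{1/5})$.
\end{proof}

\begin{lemma}\label{l:appear}
Let $D$ be large and $L\leq D^{1/(10d)}$. Let $A(x)$, $x\in\Z^d$, be the translates of an event of probability $p\geq\exp(-D^{1/10})$ determined by the restriction of $\I$ to $B(L)$.
Let $\Xi$ be a finite set of points at mutual distances at least $2D$, with $p|\Xi|\geq D$.
Then, with probability at least $1-D^{-1/5}$, the event $A(x)$ occurs for at least $D/2$ points $x\in\Xi$.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:decoupling} with $k=2$, the variance of the number of such points divided by its squared mean is at most $D^{-1}+D^{-1/4}+p^{-2}\exp(-D^{1/5})$. Apply Chebyshev's inequality.
\end{proof}

\section{Proof of Theorems~\ref{thm:independent} and \ref{thm:self}: construction of landmarks}\label{sec:landmarks}

This section proves the following proposition. In it, events are regarded as sets of subgraphs of $\Z^d$.

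\begin{proposition}\label{p:landmarks}
For each integer $M\geq1$ there is an integer $s$ such that the following holds for all large multiples $n$ of $s$, with $N=n^d$.
There are a set $W$ with $|W|\leq e^{C_MN}$ and events $A(w,x)$, $A'(w,x)$, $w\in W$, $x\in\Z^d$. They are the translates of $A(w,0)$ and $A'(w,0)$, are determined by the restriction of the graph to $B(x,N^2)$, and require $x$ to be a vertex. Moreover:
\begin{itemize}
\item[(a)] the events $A(w,0)$ are disjoint, and $p:=\sum_{w\in W}\P(A(w,0))\geq e^{-C_MN}$;
\item[(b)] $\P(A'(w,0))\leq e^{-N}p$ for all $w\in W$;
\item[(c)] if $f:G\to G'$ is an $M$-quasi-isometry between connected subgraphs of $\Z^d$ and $G\in A(w,x)$, then $G'\in A'(w,f(x))$.
\end{itemize}
\end{proposition}

In Section~\ref{sec:copies} we define a local notion of distorted copy which is preserved by quasi-isometries.
In Section~\ref{sec:models} we introduce a large family of finite graphs and show that they can be recognized from their copies.
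In Section~\ref{sec:probability} we bound from below the probability that $\I$ contains them.
We complete the proof in Section~\ref{sec:pigeonhole}.

\subsection{Copies of finite graphs}\label{sec:copies}

\begin{lemma}\label{l:lift}
Let $f:G\to G'$ be an $M$-quasi-isometry and $\gamma'$ a path in $G'$ starting at $f(x)$.
There is a path $\gamma$ in $G$ starting at $x$ such that $f(\gamma)$ and $\gamma'$ are at Hausdorff distance at most $6M^3$.
If $\gamma'$ ends at $f(y)$, then $\gamma$ can be chosen to end at $y$.
\end{lemma}
\begin{proof}
Write $\gamma'=(y_0,\dots,y_\ell)$ with $\ell\geq1$, repeating a vertex if necessary. Choose $x_i$ with $\rho_{G'}(f(x_i),y_i)\leq M$, using the prescribed endpoints.
Then $\rho_G(x_i,x_{i+1})\leq M(3M+1)\leq4M^2$. Join the $x_i$ by geodesics. The image of the geodesic from $x_i$ stays within $4M^3+2M$ of $y_i$.
\end{proof}

\begin{definition}\label{def:copy}
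Let $S$ be a finite connected graph with a root $o$, and let $\Lambda\geq1$ be an integer.
A \emph{$\Lambda$-copy of $S$ at $x$} in $G$ is a $\Lambda$-embedding $\varphi:S\to G$ with $\varphi(o)=x$ and the following property:
every path in $G$ that starts in $\varphi(S)$ and avoids $B_G(x,\Lambda)$ stays within distance $\Lambda$ of $\varphi(S)$.
\end{definition}

Thus a copy is attached to the rest of $G$ only near $x$.
Its image lies in $B_G(x,\Lambda|S|)$. A path that violates the last condition can be stopped when it first gets to distance $\Lambda+1$ from the image.
Hence the existence of a $\Lambda$-copy of $S$ at $x$ is determined by the subgraph induced on $B_G(x,4\Lambda|S|)$.

\begin{lemma}\label{l:push}
If $\varphi$ is a $\Lambda$-copy of $S$ at $x$ in $G$ and $f:G\to G'$ is an $M$-quasi-isometry, then $f\circ\varphi$ is an $8M^3\Lambda$-copy of $S$ at $f(x)$.
\end{lemma}
\begin{proof}
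The composition is a $2M\Lambda$-embedding. Let $\gamma'$ start in $f(\varphi(S))$ and avoid $B_{G'}(f(x),8M^3\Lambda)$. Let $\gamma$ be the path starting in $\varphi(S)$ given by Lemma~\ref{l:lift}.
The distance from $f(\gamma)$ to $f(x)$ exceeds $8M^3\Lambda-6M^3\geq M\Lambda+M$, so $\gamma$ avoids $B_G(x,\Lambda)$.
It therefore stays within $\Lambda$ of $\varphi(S)$. Consequently $\gamma'$ stays within $6M^3+M\Lambda+M\leq8M^3\Lambda$ of $f(\varphi(S))$.
\end{proof}

\subsection{Patterns and their models}\label{sec:models}

Let $s\geq2$, let $n$ be a multiple of $s$, and put $V=\{0,\dots,n-1\}^d$ and $N=n^d$. Partition $V$ into cubic blocks of side $s$.
For a permutation $\sigma$ of $V$ that preserves each block, consider the simple graph on $V$ whose edges are the nearest-neighbor pairs and the pairs $\{v,\sigma(v)\}$ with $\sigma(v)\neq v$.
We call such a graph a \emph{pattern}. Its degrees are at most $2d+2$.
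Let $\mathcal H$ contain one pattern from each isomorphism class. Then, for some $c_0=c_0(d)>0$,
\begin{equation}\label{eq:count}
(c_0s^d)^N\leq|\mathcal H|\leq s^{dN}.
\end{equation}
Indeed, the number of permutations lies between $(s^d/e)^N$ and $s^{dN}$, and each pattern comes from at most $(2d+3)^N$ of them.
An isomorphism from a pattern onto a given graph maps a fixed spanning tree of the grid $V$ into that graph, and the vertex map determines the pattern.
So each isomorphism class contains at most $N(2d+2)^N$ patterns.

An integer $m_0=m_0(d)\geq3$ will be fixed in Section~\ref{sec:probability}. Let $K$ be a large integer.

\begin{definition}\label{def:model}
A \emph{$K$-model} of a pattern $H$ is a connected graph $S$ with at most $N^{3/2}$ vertices, a root $o$, vertices $h_v$ and sets $Q_v\ni h_v$, $v\in V$, with the following properties. We call the sets $Q_v$ \emph{hubs}.
\begin{itemize}
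\item[(M1)] $Q_v\subset B_S(h_v,K^{1/400})$, and $\rho_S(h_v,h_w)\geq K$ for $v\neq w$.
\item[(M2)] At least $m_0$ components of $S\setminus Q_v$ contain a vertex at distance at least $K/2$ from $h_v$.
\item[(M3)] If $B=B_S(y,K^{1/100})$ meets no hub, then fewer than $m_0$ components of $S\setminus B$ contain a vertex at distance at least $K^{1/2}$ from $y$.
\item[(M4)] If $\{v,w\}$ is an edge of $H$, some path from $h_v$ to $h_w$ stays at distance at least $K/2$ from all other $h_z$. If it is not, every path from $h_v$ to $h_w$ meets a third hub.
\item[(M5)] There is a path $o=o_0,o_1,\dots,o_K$ in which $o_0$ has degree $1$ in $S$ and $o_1,\dots,o_{K-1}$ have degree $2$.
\end{itemize}
\end{definition}

Properties (M2) and (M3) distinguish the hubs from all other places, and (M4) then recovers the edges.

\begin{lemma}\label{l:recognize}
Let $K$ be large, and let $S$ and $S'$ be $K$-models of patterns $H$ and $H'$. If there are $K^{1/400}$-quasi-isometries from $S$ to $S'$ and from $S'$ to $S$, then $H$ and $H'$ are isomorphic.
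\end{lemma}
\begin{proof}
Put $\Lambda=K^{1/400}$ and $a=\Lambda^4=K^{1/100}$. Let $f:S\to S'$ be a $\Lambda$-quasi-isometry. Fix $v\in V$ and put $y=f(h_v)$.
By (M2) there are $m_0$ vertices, in different components of $S\setminus Q_v$, whose images are at distance at least $K/(2\Lambda)-\Lambda\geq K^{1/2}$ from $y$.

These images lie in different components of $S'\setminus B_{S'}(y,a)$.
Otherwise Lemma~\ref{l:lift} would join two of the vertices by a path whose image stays at distance more than $\Lambda^4-6\Lambda^3>2\Lambda^2$ from $y$. Such a path avoids $Q_v$, because $f(Q_v)\subset B_{S'}(y,2\Lambda^2)$.
By (M3), the ball $B_{S'}(y,a)$ must meet a hub of $S'$. Hence there is $\pi(v)\in V$ with
\[
\rho_{S'}(f(h_v),h'_{\pi(v)})\leq2a.
\]
By (M1) the map $\pi$ is injective, and so it is a bijection of $V$.

Let $\{v,w\}$ be an edge of $H$ and $\gamma$ the path given by (M4). Join $h'_{\pi(v)}$, the successive points of $f(\gamma)$, and $h'_{\pi(w)}$ by geodesics.
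The resulting path stays within $2a$ of $f(\gamma)$. Its distance from $h'_{\pi(z)}$, for $z\neq v,w$, is thus at least $K/(2\Lambda)-\Lambda-4a>\Lambda$.
It meets no third hub, so $\{\pi(v),\pi(w)\}$ is an edge of $H'$.
By symmetry, $H'$ has no more edges than $H$. Hence $\pi$ is an isomorphism.
\end{proof}

\begin{lemma}\label{l:multiplicity}
Let $K$ be large and $\Lambda\leq K^{1/2000}$. Let $G$ be a connected subgraph of $\Z^d$ and $x\in G$.
At most $(2\Lambda+3)^d$ patterns in $\mathcal H$ have a $K$-model with a $\Lambda$-copy at $x$ in $G$.
\end{lemma}
\begin{proof}
Let $\varphi$ be a $\Lambda$-copy at $x$ of a model $S$. Remove from $S$ the vertices $o_i$ with $i<4\Lambda^2$. By (M5), the remaining graph $S^\circ$ is connected.
The points of $\varphi(S^\circ)$ are at distance at least $3\Lambda$ from $x$, and the images of neighbors are at distance at most $2\Lambda$ from each other.
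So $\varphi(S^\circ)$ lies in one component $U$ of $G\setminus B_G(x,\Lambda)$.
Every point of $\varphi(S)$ is within $5\Lambda^3$ of $U$. By Definition~\ref{def:copy}, every point of $U$ is within $\Lambda$ of $\varphi(S)$.

Suppose that a copy $\varphi'$ of another model $S'$ gives the same component $U$. Then $\varphi(S)$ and $\varphi'(S')$ are at Hausdorff distance at most $6\Lambda^3$.
Any map $f:S\to S'$ with $\rho_G(\varphi'(f(y)),\varphi(y))\leq6\Lambda^3$ for all $y$ is a $14\Lambda^4$-quasi-isometry, by the triangle inequality. The same holds in the opposite direction.
As $14\Lambda^4\leq K^{1/400}$, Lemma~\ref{l:recognize} shows that the two patterns are isomorphic.

Finally, each component of $G\setminus B_G(x,\Lambda)$ contains a point of $B(x,\Lambda+1)$. So there are at most $(2\Lambda+3)^d$ components.
\end{proof}

\subsection{Bounds on the probability of a model}\label{sec:probability}

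It is essential that the constant $C_1$ in the next lemma does not depend on $s$.

\begin{lemma}\label{l:model}
There are $m_0$ and $C_1$, depending only on $d$, with the following property. For every $s$, all $K\geq K_0(s)$, all multiples $n\geq n_0(s,K,u)$ of $s$, and every pattern $H$,
\[
\P\big(\I\text{ contains a $1$-copy at $0$ of a $K$-model of }H\big)\geq K^{-C_1N}.
\]
\end{lemma}
\begin{proof}
Let $q$ be a large integer, to be chosen in Step~3 depending only on $d$, and put $m_0=q^2-2d-2$.

\smallskip\noindent\emph{Step 1: a drawing of $H$.}
Let $\Theta=\{(i/q,j/q,1,0,\dots,0):1\leq i,j\leq q\}\subset\R^d$. For $v\in\Z^d$ and $\theta\in\Theta$, we call the segment from $10v$ to $10v+\theta$ a \emph{spoke} at $v$.
For distinct $\theta,\theta'\in\Theta$ and $t,t'\geq0$, a comparison of the first three coordinates gives
\begin{equation}\label{eq:angle}
|t\theta-t'\theta'|\geq\max(t,t')/(2q).
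\end{equation}
For each pair of spokes at sites $v\neq w$ with $|v-w|\leq s$, choose a polygonal arc between their tips.
We require it to avoid the lines $10z+\R e_3$ and, apart from its endpoints, the cubes $10z+[-1,1]^d$, for all $z\in\Z^d$.
We make the choice periodic under $10\Z^d$, so there are finitely many shapes.
Since $d\geq3$, we can put the arcs in general position, so that different arcs meet only at common endpoints.

Given $H$, assign to the edges at each $v\in V$ different spokes at $v$.
The \emph{curve} of an edge consists of its two spokes and the arc between them.
Every unassigned spoke at a site of $V$ is also called a curve. There are at least $m_0$ of these at each site.
By periodicity and compactness, there is $\eta>0$, depending only on $d$, $q$ and $s$, such that points on different curves are at distance at least $5\eta$ unless they lie on spokes at the same site.
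The same holds for a curve and the ray $\{-te_3:t\geq0\}$, if we regard the ray as a spoke at $0$. The bound \eqref{eq:angle} also holds for $\theta'=-e_3$.

\smallskip\noindent\emph{Step 2: hubs and tubes.}
Dilate the drawing by $K$. Put $b=1000q$, $h_v=10Kv$ and $Q_v=B(h_v,2b)$.
Let $\delta(z)$ be the distance from $z\in\R^d$ to $\{h_v:v\in V\}$, and let
\[
\tau(z)=\min\{\delta(z)/(10q),\ \eta K\}.
\]
Truncate each curve by deleting the points with $\delta(z)<b$. Its \emph{tube} is the union of the boxes $B(z,\tau(z))$ over the remaining points $z$.
At these points $\tau(z)\geq100$ when $K$ is large.
By Step~1, points $z,z'$ on different truncated curves satisfy $|z-z'|\geq5\max(\tau(z),\tau(z'))$, and $z$ is at distance at least $5\tau(z)$ from the ray.
So the tubes are disjoint from each other and from the ray.
A tube is also at distance at least $0.9K$ from every $h_v$ that is not an end of its curve.

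\smallskip\noindent\emph{Step 3: trips.}
To each spoke at $v\in V$ we attach a route that starts at the truncated end of this spoke.
If the spoke is assigned to an edge $\{v,w\}$, the route follows the truncated curve to its end near $h_w$. Otherwise it goes out to the tip of the spoke and back.
Choose successive points $z_0,\dots,z_\ell$ along the route, including its ends and its turning point if it has one, with $|z_{i+1}-z_i|\leq\tau(z_i)/10$. Note that $z_0\in\Z^d$.
The part of the route where $\tau<\eta K$ and $\delta<K$ lies on the spokes and needs at most $Cq\log K$ points. The rest needs a number of points that is bounded independently of $K$.
So we can take $\ell\leq Cq\log K$ for large $K$.

From any point of $B(z_i,\tau(z_i)/4)$, the walk enters $B(z_{i+1},\tau(z_{i+1})/4)$ before leaving $B(z_i,\tau(z_i))$ with probability at least $c(d)>0$, by the invariance principle.
A \emph{trip} is a walk from $z_0$ that performs these $\ell$ moves in turn, stopped at the end of the last one.
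It stays in the tube, and it starts and ends in hubs.
The walk from $z_0$ makes a trip with probability at least $K^{-C_0q}$, where $C_0$ depends only on $d$.

Put $a=K^{1/100}$ and $k_0=\lfloor m_0/3\rfloor$. A trip is \emph{good} if it lasts at most $K^3$ steps and contains no times $t_0<\dots<t_{k_0}$ with
\begin{equation}\label{eq:returns}
t_i-t_{i-1}\geq K^{1/2}/2\quad\text{and}\quad|X_{t_i}-X_{t_0}|\leq2a\qquad\text{for }1\leq i\leq k_0.
\end{equation}
A tube has diameter at most $C_{q,s}K$, so the walk stays in it for $K^3$ steps with probability at most $\exp(-c_{q,s}K)$.
By \eqref{eq:standard} and the Markov property, the probability that \eqref{eq:returns} holds for some times with $t_0\leq K^3$ is at most
\[
2K^3\Big(Ca^d\sum_{t\geq K^{1/2}/2}t^{-d/2}\Big)^{k_0}
\leq2K^3\big(CK^{d/100-(d-2)/4}\big)^{k_0}\leq2K^{3-k_0/5}.
\]
Since $k_0$ is of order $q^2$, we can now fix $q=q(d)$ with $k_0/5\geq C_0q+4$.
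For large $K$, the walk then makes a good trip with probability at least $K^{-C_0q}/2$.

\smallskip\noindent\emph{Step 4: the tour.}
The $q^2N$ routes form a connected directed multigraph on $V$, which contains each edge of $H$ in both directions and some loops. Fix an Euler circuit of it starting at $0$.
Take an integer $L\leq C_sKn$ so large that all tubes and hubs lie in $B(L/2)$.
Consider the event that exactly one trajectory visits $B(L)$, and that it behaves as follows.
\begin{itemize}
\item It enters $B(L)$ at $-Le_3$ and goes straight to $h_0=0$.
\item For each route in the order of the circuit, it follows a prescribed path of bounded length in the current hub, which traverses all edges of the hub and ends at the start of the route. It then makes a good trip.
\item It follows a shortest path in $Q_0$ to $0$, goes straight to $-Le_3$, and leaves $B(L)$ forever.
\end{itemize}
By properties (1) and (2) of Section~\ref{sec:model}, the strong Markov property and \eqref{eq:escape}, this event has probability at least
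\[
u\,e^{-u\,\capa(B(L))}\,(c/L)^2\,(2d)^{-2L}\,\big(c(d)K^{-C_0q}\big)^{q^2N}.
\]
For fixed $s$ and $K$ we have $\capa(B(L))+L\leq C_{s,K}\,n^{d-2}=o(N)$ as $n\to\infty$.
So the probability is at least $K^{-C_1N}$ with $C_1=2C_0q^3$, if $K$ and then $n$ are large.

\smallskip\noindent\emph{Step 5: the tour traces a model.}
Let $o=-(2b+K)e_3$. Let $S$ be the union of the hubs with all their edges, the trips, and the segment from $o$ to $Q_0$.
It is joined to the rest of $\I$ only by the edge $\{o,o-e_3\}$. Hence the inclusion is a $1$-copy of $S$ at $o$.
By translation invariance, it remains to check that $S$ is a $K$-model of $H$.

We have $|S|\leq(2L+1)^d\leq N^{3/2}$ for large $n$, and (M1) and (M5) are clear.
Every connected subgraph of $S$ that avoids the hubs lies in a single tube or in the ray.
This gives (M4). It also gives (M2), because the trip along an unassigned spoke at $v$ reaches distance $K/2$ from $h_v$.

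To prove (M3), let $B=B_S(y,a)$ meet no hub. If $B$ lies in the ray, then $S\setminus B$ has at most two components.
Otherwise $B$ lies in one tube, which is used by at most two trips and meets at most two hubs.
At most two components of $S\setminus B$ contain one of these hubs, and all other components lie in the tube.
Each vertex of such a component lies on an excursion of a trip from $B$ to $B$, and the interior of this excursion lies in the same component.
If the vertex is at distance at least $K^{1/2}$ from $y$, the excursion lasts at least $K^{1/2}/2$ steps.
A good trip has at most $k_0-1$ such excursions, since otherwise the start of the first one and the ends of $k_0$ of them would satisfy \eqref{eq:returns}.
The number of components in (M3) is therefore at most $2+2(k_0-1)<m_0$.
\end{proof}

\subsection{Choice of the distortion}\label{sec:pigeonhole}

\begin{proof}[Proof of Proposition~\ref{p:landmarks}]
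Put $\Gamma=4000\,C_1\log(8M^3)$ and choose $s$ with $c_0s^d\geq e^{\Gamma+2}$.
Then fix $K$ large enough for Lemmas~\ref{l:multiplicity} and \ref{l:model}, and such that
\[
J:=\Big\lfloor\frac{\log K}{2000\log(8M^3)}\Big\rfloor\geq\frac{\log K}{4000\log(8M^3)}.
\]
Both $s$ and $K$ depend only on $d$ and $M$.
For $0\leq j\leq J$ let $\Lambda_j=(8M^3)^j$, so that $\Lambda_j\leq K^{1/2000}$.
Let $E_j(H,x)$ be the event that some $K$-model of $H$ has a $\Lambda_j$-copy at $x$.
For large $n$ we have $4\Lambda_jN^{3/2}\leq N^2$, so this event is determined by the restriction of the graph to $B(x,N^2)$.
Put $\lambda_j(H)=\P(E_j(H,0))$. By Lemma~\ref{l:model}, and Lemma~\ref{l:push} applied to the identity,
\[
K^{-C_1N}\leq\lambda_0(H)\leq\dots\leq\lambda_J(H)\leq1.
\]
Hence for each $H\in\mathcal H$ there is $j=j(H)<J$ with
\begin{equation}\label{eq:step}
\lambda_{j+1}(H)\leq K^{C_1N/J}\lambda_j(H)\leq e^{\Gamma N}\lambda_j(H).
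\end{equation}
The pair $(j(H),\lfloor\log\lambda_{j(H)}(H)\rfloor)$ takes at most $C_MN$ values.
By \eqref{eq:count}, it is constant on a set $W\subset\mathcal H$ with
\[
e^{(\Gamma+2)N}/(C_MN)\leq|W|\leq s^{dN}.
\]
Let $j$ be the common value of $j(H)$ on $W$, and let $\lambda=\min_{w\in W}\lambda_j(w)$. Order $W$ and define
\[
A(w,x)=E_j(w,x)\setminus\bigcup_{w'<w}E_j(w',x),\qquad A'(w,x)=E_{j+1}(w,x).
\]
Property (a) holds because $p\geq\lambda\geq K^{-C_1N}$, and (c) follows from Lemma~\ref{l:push}.
By Lemma~\ref{l:multiplicity},
\[
p=\P\Big(\bigcup_{w\in W}E_j(w,0)\Big)\geq\frac{|W|\lambda}{(2\Lambda_j+3)^d},
\]
whereas $\P(A'(w,0))\leq e^{\Gamma N+1}\lambda$ by \eqref{eq:step}.
Thus $\P(A'(w,0))\leq C_MNe^{-2N}p$, which gives (b) for large $n$.
\end{proof}

\section{Proof of Theorems~\ref{thm:independent} and \ref{thm:self}: matching of landmarks}\label{sec:matching}

We treat the two theorems together. Let $\I'$ be either an independent copy of $\I$ or $\I$ itself, and fix an integer $M\geq1$.
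Lemma~\ref{l:rich} shows that there is a group of about $\log R$ landmarks near every point of $B(R)$.
Lemma~\ref{l:match} shows that no such group has a distorted copy, except near itself when $\I'=\I$.

Let $R$ be large and $k=\lceil\log R\rceil$. Take the smallest multiple $n$ of $s$ for which $N=n^d$ satisfies
\[
D:=\lceil e^{N/(10d)}\rceil\geq(\log R)^{20d}.
\]
Then $D\leq(\log R)^{40d}$, and both $2k$ and $N^2$ are at most $D^{1/(10d)}$.
We use the events and the number $p$ given by Proposition~\ref{p:landmarks} for this $n$. Note that $1/p$ and $|W|$ are at most $D^{C_M}$.
We call $x$ a \emph{landmark} if $\I\in A(w,x)$ for some $w\in W$. Define
\[
\mathbb L=2D^2\Z^d,\qquad r=2D^2\lceil(D/p)^{1/d}\rceil,\qquad \Xi_z=\mathbb L\cap B(z,r)\quad(z\in\mathbb L),
\]
and $D_1=(2r)^{10d}$. Then
\begin{equation}\label{eq:scales}
D\leq p|\Xi_z|\leq CD,\qquad pr^d\leq CD^{2d+1},\qquad r\leq D_1\leq(\log R)^{C_M}.
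\end{equation}
We say that $z\in\mathbb L$ is \emph{rich} if $\Xi_z$ contains at least $k$ landmarks.

\begin{lemma}\label{l:rich}
For large $R$, with probability at least $1-1/R$, every $x\in B(R)$ is within distance $4kD_1$ of a rich point.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:appear}, a given $z\in\mathbb L$ fails to be rich with probability at most $D^{-1/5}$. This event is determined by the restriction of $\I$ to $B(z,2r)$.
Choose $k$ points of $\mathbb L$ in $B(x,4kD_1)$ at mutual distances at least $2D_1$.
By Lemma~\ref{l:decoupling}, applied with $2r$ and $D_1$ in place of $L$ and $D$, the probability that none of them is rich is at most
$2D^{-k/5}+\exp(-D_1^{1/5})\leq R^{-d-2}$. Now sum over $x$.
\end{proof}

\begin{definition}
A \emph{match} consists of points $z\in\mathbb L\cap B(2R)$ and $z'\in B(R^2)$, distinct points $x_1,\dots,x_k\in\Xi_z$, points $y_1,\dots,y_k\in B(z',2Dr)$ at mutual distances at least $2D$, and $w_1,\dots,w_k\in W$, such that
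\begin{equation}\label{eq:match}
\I\in A(w_i,x_i)\quad\text{and}\quad\I'\in A'(w_i,y_i)\qquad\text{for }1\leq i\leq k.
\end{equation}
In the case $\I'=\I$ we also require $|z-z'|\geq5Dr$.
\end{definition}

\begin{lemma}\label{l:match}
For large $R$, the probability that there is a match is at most $1/R$.
\end{lemma}
\begin{proof}
Fix all the points and all the $w_i$. If $\I'=\I$, the $2k$ points $x_i,y_i$ are at mutual distances at least $2D$, and we apply Lemma~\ref{l:decoupling} to all of them.
If $\I'$ is independent of $\I$, we apply it to each graph separately. In both cases \eqref{eq:match} has probability at most
\[
4\prod_{i=1}^k\P(A(w_i,0))\,\P(A'(w_i,0))+5\exp(-D^{1/5}).
\]
There are at most $CR^{3d}$ pairs $(z,z')$. For each pair there are at most $D^{C_Mk}$ choices of the other data.
By parts (a) and (b) of Proposition~\ref{p:landmarks}, the probability of a match is thus at most
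\[
CR^{3d}\Big[\big(p|\Xi_0|\cdot(4Dr+1)^d\,e^{-N}p\big)^k+D^{C_Mk}\exp(-D^{1/5})\Big].
\]
By \eqref{eq:scales} and the bound $e^{-N}\leq CD^{-10d}$, the expression in round brackets is at most $CD^{3d+2-10d}\leq1/D$.
The claim follows because $k\geq\log R$, $D\to\infty$ and $k\log D=o(D^{1/5})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:independent} and of the upper bound in Theorem~\ref{thm:self}]
Let $R$ run through the powers of $2$. By the Borel--Cantelli lemma, almost surely, for all large $R$ the event of Lemma~\ref{l:rich} holds and there is no match.
We also assume that the conclusion of Lemma~\ref{l:distance} holds for $\I$ and $\I'$.

Let $f:\I\to\I'$ be an $M$-quasi-isometry. For large $R$, Lemma~\ref{l:distance} gives
\begin{equation}\label{eq:upper}
|f(x)-f(y)|\leq D|x-y|\qquad\text{for }x,y\in\I\cap B(3R).
\end{equation}
Taking for $y$ a fixed vertex, we see that $f$ maps $\I\cap B(3R)$ into $B(R^2)$ once $R$ is large, depending on $f$.
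Lemma~\ref{l:distance} for $\I'$ then shows that, for $x,y\in\I\cap B(3R)$ with $|x-y|\geq2D^2$,
\begin{equation}\label{eq:lower}
|f(x)-f(y)|\geq(2\log R)^{-8d}\big(|x-y|/M-M\big)\geq2D.
\end{equation}

Let $x\in\I\cap B(R)$. Take a rich point $z\in B(x,4kD_1)$ and distinct landmarks $x_1,\dots,x_k\in\Xi_z$, with $\I\in A(w_i,x_i)$.
Put $y_i=f(x_i)$ and $z'=y_1$. Part (c) of Proposition~\ref{p:landmarks} gives \eqref{eq:match}.
By \eqref{eq:upper} and \eqref{eq:lower}, the $y_i$ lie in $B(z',2Dr)$ and are at mutual distances at least $2D$.

If $\I'$ is independent of $\I$, we have found a match, which is a contradiction. So almost surely there is no $M$-quasi-isometry. Since $M$ is an arbitrary integer, this proves Theorem~\ref{thm:independent}.

If $\I'=\I$, the absence of a match forces $|z-z'|<5Dr$. Therefore
\[
|f(x)-x|\leq|f(x)-f(x_1)|+|z'-z|+|z-x|\leq D(4kD_1+r)+5Dr+4kD_1\leq(\log R)^{C_M}.
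\]
Taking for $R$ the least power of $2$ with $R\geq|x|$, we obtain the upper bound in Theorem~\ref{thm:self}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:self}: the automorphism]
Let $R$ be a large power of $4$ and $\ell=\lceil(\log R)^{1/d}\rceil$.
Let $T(x)$ be the event that the restriction of $\I$ to $B(x,2\ell)$ is the union of the segments $[x-2\ell e_3,x]$ and $[x-\ell e_1,x+\ell e_1]$.
A single trajectory can trace this tree in $8\ell$ steps. So, by \eqref{eq:standard}--\eqref{eq:nu},
\[
\P(T(x))\geq\exp(-C\ell^{d-2})\geq R^{-1/2}.
\]
Apply Lemma~\ref{l:appear} with $D=R^{1/2}$ to a set of at least $cR^{d/2}$ points of $B(R)\setminus B(R/2)$ at mutual distances at least $2D$.
By the Borel--Cantelli lemma, almost surely, for every large $R$ the event $T(x)$ occurs at some point $x$ of this annulus.
Choose one such point for each $R$, and exchange the two arms $[x,x\pm\ell e_1]$ at all chosen points.
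This is an automorphism of $\I$. It moves each tip $y=x+\ell e_1$ by $2\ell\geq(\log|y|)^{1/d}$.
\end{proof}

\end{document}
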